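\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Af}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}[1]{\mathrm{BP}\langle #1\rangle}
\newcommand{\HZ}{\mathrm H\mathbb Z}
\newcommand{\HH}{\mathrm H}
\newcommand{\D}{\mathcal D}
\newcommand{\Ch}{\mathcal P}
\newcommand{\Oi}{\Omega^\infty}
\newcommand{\rM}{\widetilde M}
\newcommand{\FQ}{\mathrm{FQSm}}

\newtheorem{lm}{Lemma}[section]
\newtheorem{tm}[lm]{Theorem}
\newtheorem{prop}[lm]{Proposition}
\newtheorem{cl}[lm]{Corollary}
\newtheorem*{tm*}{Theorem}
\theoremstyle{definition}
\newtheorem{df}[lm]{Definition}
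\theoremstyle{remark}
\newtheorem{xm}[lm]{Example}

\begin{document}

\title{Algebraic cobordism and Wilson spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that over a field of characteristic $0$ the motives of the infinite loop spaces of algebraic cobordism are direct sums of pure Tate motives. This confirms the Wilson space hypothesis of Hopkins. We also prove purity for the infinite loop spaces twisted by an arbitrary effective Chow motive. As a consequence, the unstable operations used in the study of Morava K-theories act on all motivic spaces.
\end{abstract}

\section{Introduction}

\subsection{State of the art}
Much of what is known about K-theory of twisted varieties comes from the simple geometry of its classifying spaces. They are unions of Grassmannians, so their motives are sums of pure Tate motives. Their twisted forms are generalized Severi--Brauer varieties, which still have Chow motives. The first fact gives Chern classes and $\lambda$-operations. The second ties K-theory to the Brauer group, as in Panin's computation for projective homogeneous varieties~\cite{Pa}.

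Sechin--Semenov~\cite{SeSe}, Lavrenov--Petrov~\cite{LP} and Lavrenov--Sechin~\cite{LS} showed that Morava K-theories are related in a similar way to the Rost invariant and to invariants of higher degree. Here no analogue of the Grassmannians has been available. Its place is taken by Vishik's classification of operations~\cite{Vi}, which applies to cycle groups of smooth varieties. It does not cover higher cobordism groups or \v Cech simplicial schemes, where the cohomological invariants themselves live.

The main results of the present paper, Theorems~\ref{tm:twisted} and~\ref{tm:wilson}, say that the classifying spaces of algebraic cobordism have pure Tate motives, and that their twisted versions have pure motives.

\subsection{Overview of Wilson spaces}
Wilson~\cite{Wi1} proved that each even space $\underline{\MU}_{2b}$ in the $\Omega$-spectrum of complex cobordism has free homology concentrated in even degrees. He proved the same $p$-locally for $\underline{\BP n}_{2w}$ with $w\leq 1+p+\ldots+p^n$, see~\cite{Wi2}. These theorems underlie the Hopf ring of Ravenel--Wilson~\cite{RW} and the theory of unstable operations. Hill--Hopkins~\cite{HH} established a $C_2$-equivariant version.

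Hopkins conjectured that the motivic counterparts $\Oi\Sigma^{2b,b}\MGL$ of these spaces have pure Tate motives. This statement is known as the \emph{Wilson space hypothesis}. It was proposed in connection with the problem of algebraizing vector bundles on affine cellular varieties, see~\cite{AF,AFH,HJNTY}. It has been investigated by Bachmann and Hopkins, but we know of no published proof.

Two earlier results are essential for us. Voevodsky~\cite{Vo} computed the motives of motivic Eilenberg--MacLane spaces. They are mixed Tate, but in general not pure. Elmanto--Hoyois--Khan--Sosnilo--Yakerson~\cite{EHKSY} described the spaces of $\MGL$ as moduli of finite quasi-smooth derived schemes. For $b=0$ this leads to a model built from smooth open parts of Hilbert schemes~\cite{BEHKSY}.

\subsection{Statement of results}
Let $k$ be a field of characteristic $0$. We write $\{b\}$ for the twist $(b)[2b]$ of motives and for the suspension $\Sigma^{2b,b}$ of motivic spectra. We denote by $M(Z)$ the integral Voevodsky motive of a motivic space $Z$.

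\begin{tm*}[Theorem~\ref{tm:wilson}]
For every integer $b$ one has
$$
M\big(\Oi\MGL\{b\}\big)\cong\bigoplus_{i\geq0}\HH_{2i}\big(\underline{\MU}_{2b},\,\ZZ\big)\otimes\ZZ\{i\}.
$$
The same holds with $\ZZ_{(p)}$-coefficients for $\Oi\BP n\{w\}$ if $w\leq1+p+\ldots+p^n$.
\end{tm*}

We deduce this from a theorem about arbitrary varieties. Call a motive \emph{pure} if it is a direct summand of a possibly infinite direct sum of effective Chow motives.

\begin{tm*}[Theorem~\ref{tm:twisted}]
Let $X$ be a smooth projective variety over $k$, and $b\geq1$. Then the motive of $\Oi(\MGL\wedge X_+\{b\})$ is pure.
\end{tm*}

For a twisted flag variety $X$ these spaces are twisted forms of products of Wilson spaces.

It follows that every operation $\Omega^b\to\Omega^c$ on smooth varieties is induced by a map of motivic spaces (Corollary~\ref{cl:op}). Another consequence is the motivic form of Wilson's splitting. It shows that in a range of weights $\BP n$-cohomology of any motivic space has no $v_n$-torsion (Corollary~\ref{cl:split}).

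The method also attaches to a Galois cohomology class of any degree a sequence of smooth varieties playing the role of Severi--Brauer varieties (Theorem~\ref{tm:sb}). We do not know whether a single variety suffices. We also do not treat positive characteristic, or the twisted spaces with $b\leq0$.

\subsection{Plan of the proof}
We bound the weights of the motive from both sides.

The slice filtration builds $\Oi(\MGL\wedge X_+\{b\})$ from Eilenberg--MacLane spaces. Their motives are made of compactly supported motives of symmetric powers, and so have weights $\geq0$. We show that this bound survives the passage to the limit, together with a finiteness property.

The opposite bound is the main new ingredient.

\begin{tm*}[Theorem~\ref{tm:smooth}]
Let $F$ be a presheaf of spaces on affine schemes of finite type over a countable field, with countable homotopy groups. Assume that $F$ satisfies closed gluing and that each of its points comes from a smooth affine variety. Then $F$ is motivically equivalent to the colimit of a sequence of smooth affine varieties.
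\end{tm*}

The idea is to attach each cell as a singular affine scheme and then to thicken the result to a smooth one. Both hypotheses are familiar from~\cite{EHKSY,HJNTY}, and they hold for the moduli of finite quasi-smooth schemes. Since smooth varieties have weights $\leq0$, our motive is a colimit of Chow motives. The finiteness property then gives a Mittag-Leffler condition, which implies purity.

For $b\leq0$ and for $\BP n$ we exhibit the space as the image of an idempotent on a product of spaces that are already understood.

\subsection{Organization of the paper}
In Section~\ref{sec:mot} we recall the Chow weight structure and prove a criterion of purity. Section~\ref{sec:cob} collects the results on cobordism that we use. The two weight bounds are obtained in Sections~\ref{sec:slice} and~\ref{sec:smooth}. In Section~\ref{sec:res} we prove the main theorems and their corollaries.

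\section{Background on motives}
\label{sec:mot}

\subsection{Connectivity}
By a sheaf we mean a Nisnevich sheaf of spaces on smooth $k$-schemes. Motives are objects of the stable $\infty$-category $\mathrm{DM}^{\mathrm{eff}}(k,\ZZ)$. The functor $M$ preserves colimits and takes products to tensor products. The reduced motive of a pointed sheaf is denoted by $\rM$.

A motive is \emph{$c$-effective} if it has the form $N\{c\}$. The functor $N\mapsto N\{c\}$ is fully faithful by the cancellation theorem.

Connectivity refers to the homotopy $t$-structure. The reduced motive of an $(e-1)$-connected sheaf is $e$-connective, and connectivities add under tensor products. If $C$ is compact and $e$ is large, then all maps from $C$ to $e$-connective motives vanish.

\subsection{Weights}
Let $\Ch$ be the full subcategory of effective Chow motives. Put
$$
\D_0=\{N\mid\Hom(P,N[i])=0\text{ for all }P\in\Ch,\ i>0\},\qquad\D_c=\D_0\{c\}.
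$$
We use the following properties of Bondarko's Chow weight structure~\cite{Bo}.

\begin{enumerate}[(W1)]
\item The class $\D_0$ is generated by $\Ch$ under colimits and extensions. Each of its objects is a filtered colimit of compact objects of $\D_0$.
\item Each $N\in\D_0$ receives a map from a direct sum of objects of $\Ch$ with cofibre in $\D_0[1]$. For compact $N$ the sum can be taken finite.
\item Each motive $N$ fits into a triangle $N'\to N\to N''$ with $N''\in\D_0$ and $\Hom(N'\{c\},\D_0)=0$ for all $c\geq0$.
\item For any variety $V$ the motive with compact support $M^{\mathrm c}(V)$ is a compact object of $\D_0$.
\item If $U$ is smooth, then every map from $M(U)$ to an object of $\D_0$ factors through a Chow motive.
\end{enumerate}

By (W1) and cancellation, $\D_c$ consists of the $c$-effective objects of $\D_0$. Its objects are $c$-connective, and $\D_c\otimes\D_{c'}\subseteq\D_{c+c'}$. By (W2), a map from $P\in\Ch$ to an object of $\D_c$ factors through $Q\{c\}$ for some $Q\in\Ch$. For smooth projective $V$ and $W$ one has $\Hom(M(W),M(V)\{c\})=\mathrm{CH}_{\dim W-c}(W\times V)$. Therefore
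\begin{equation}
\label{eq:dim}
\Hom(P,\D_c)=0\quad\text{for fixed }P\in\Ch\text{ and all large }c.
\end{equation}

\begin{lm}
\label{lm:approx}
Assume that for every $e$ there is a map from $N$ to an object of $\D_c$ with $e$-connective fibre. Then $N\in\D_c$.
\end{lm}
\begin{proof}
For fixed $P$ and $i$ the group $\Hom(P,N[i])$ does not change under such a map once $e$ is large. Hence $N\in\D_0$.

Contraction is $t$-exact, so the functor $f_c=\underline{\Hom}(\ZZ(c),-)(c)$ preserves connectivity. The counit $f_c\to\mathrm{id}$ is invertible on $\D_c$. Thus the cofibre of $f_cN\to N$ is $e$-connective for all $e$, and vanishes.
\end{proof}

\subsection{Motives of finite type}

\begin{df}
Let $N\in\D_0$. We say that $N$ is \emph{of finite type} if for every $c$ there are a compact $C\in\D_0$ and a map $C\to N$ with cofibre in $\D_c$. We say that $N$ is \emph{Tate-generated} if every map from an object of $\Ch$ to $N$ factors through a sum of motives $\ZZ\{i\}$.
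\end{df}

\begin{lm}
\label{lm:closure}
Each of these two properties is stable under extensions and tensor products. Suppose that for every $c$ the motive $N$ is an extension, in either order, of an object of $\D_c$ and an object having the property. Then $N$ has the property.
\end{lm}
\begin{proof}
Let $N'\to N\to N''$ be a triangle in $\D_0$. Choose $C'\to N'$ and $C''\to N''$ as in the definition, with cofibres $T',T''\in\D_c$. By (W1), the composite $C''\to N'[1]\to T'[1]$ comes from a map $D\to T'$ with $D\in\D_c$ compact. Replace $C'$ by $N'\times_{T'}D$. Then $C''\to N'[1]$ lifts to $C'[1]$. The fibre $C$ of this lift maps to $N$ with cofibre in $\D_c$. An object of $\D_c$ satisfies the condition for this $c$ with $C=0$, so the last claim follows too. The claim on tensor products is clear.

For the second property, note that $\Hom(P,N')\to\Hom(P,N)\to\Hom(P,N'')\to0$ is exact for all $P\in\Ch$, in particular for $P=\ZZ\{i\}$. This gives the claim on extensions and, with~\eqref{eq:dim}, the last claim. Finally, $N$ is Tate-generated if and only if the sum in (W2) can be taken to be a sum of motives $\ZZ\{i\}$. This condition is stable under tensor products.
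\end{proof}

\subsection{A criterion of purity}
Fix $c$. For $N\in\D_0$ and $P\in\Ch$ let $h_N(P)$ be the quotient of $\Hom(P,N)$ by the maps which factor through some $Q\{c\}$ with $Q\in\Ch$. Then $h_N$ is a module over the additive category $\Ch/\Ch\{c\}$.

\begin{lm}
\label{lm:fp}
If $N$ is of finite type, then the module $h_N$ is finitely presented.
\end{lm}
\begin{proof}
For compact $N$ apply (W2) twice. It remains to show that a map $C\to N$ in $\D_0$ with cofibre $T\in\D_c$ induces an isomorphism $h_C\cong h_N$.

Given $P\to N$, the composite to $T$ factors through some $Q\{c\}$. The map $Q\{c\}\to T$ lifts to $N$, because $C\in\D_0$. This proves surjectivity.

Suppose that the composite $P\to C\to N$ factors through $Q\{c\}$. Then $P\to C$ factors through the $c$-effective motive $Q\{c\}\times_NC$. By (W3), any map from a $c$-effective motive to $C$ factors through an object of $\D_c$. This proves injectivity.
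\end{proof}

\begin{prop}
\label{prop:pure}
Let $N\in\D_0$ be of finite type. Assume that $N$ is the colimit of a sequence of motives $M(U_i)$ of smooth varieties. Then $N$ is pure. If, moreover, $N$ is Tate-generated, then it is a direct sum of motives $\ZZ\{i\}$.
\end{prop}
\begin{proof}
By (W5), each map $M(U_i)\to N$ factors through a Chow motive. By compactness, that motive maps to a later $M(U_j)$, compatibly with the transition map if $j$ is large. Hence $N=\colim P_i$ for a sequence in $\Ch$. Denote its transition maps by $t_{il}\colon P_i\to P_l$.

Fix $i$, and choose $c$ with $\Hom(P_i,\D_c)=0$. The module $h_N=\colim h_{P_l}$ is finitely presented by Lemma~\ref{lm:fp}. So its identity factors through some $\sigma\colon h_N\to h_{P_j}$. After increasing $j$ we may assume that the composite $h_{P_i}\to h_N\to h_{P_j}$ is induced by $t_{ij}$.

For $l\geq j$ the composite $h_{P_l}\to h_N\to h_{P_j}$ is induced by some $u\colon P_l\to P_j$. The difference $ut_{il}-t_{ij}$ factors through $\Ch\{c\}$, and so is zero. It follows that for any motive $T$ the groups $\Hom(P_l,T)$ with $l\geq j$ have the same image in $\Hom(P_i,T)$. Therefore $\lim^1\Hom(P_i,T)=0$.

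For $T\in\D_0$ we also have $\Hom(P_i,T[1])=0$, so $\Hom(N,T[1])=0$ by the Milnor sequence. Thus the map of (W2) is a split epimorphism, and $N$ is pure.

In the Tate-generated case $N$ is a summand of a sum of motives $\ZZ\{i\}$. Such a summand has the same form, since $\Hom(\ZZ\{i\},\ZZ\{j\})$ is $\ZZ$ for $i=j$ and is zero otherwise.
\end{proof}

\section{Background on cobordism}
\label{sec:cob}

\subsection{Slices}
Let $\LL_j$ be the component of the Lazard ring in dimension $j$. By the theorem of Hopkins--Morel and Hoyois~\cite{Ho}, the slice filtration $f_j\MGL$ has quotients $\HZ\{j\}\otimes\LL_j$, and $f_j\MGL$ is $j$-connective.

The spectrum $\BP n$ is the quotient of $\MGL_{(p)}$ by all standard polynomial generators of $\LL_{(p)}$ except $v_1,\ldots,v_n$. The same description applies to it, with $\ZZ_{(p)}[v_1,\ldots,v_n]$ in place of $\LL$, see~\cite{LT}. It is the connective theory from which the $n$-th Morava K-theory is obtained by killing $p,v_1,\ldots,v_{n-1}$ and inverting $v_n$.

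\subsection{Eilenberg--MacLane spaces}
For a smooth projective $X$ and $r\geq1$ put $K(X,r)=\Oi(\HZ\wedge X_+\{r\})$. We use the following results of Voevodsky~\cite[Sections~2 and~3]{Vo}.

The motivic Dold--Thom theorem identifies $K(X,r)$ with the infinite symmetric power of the connected pointed space $(X\times\mathbb P^r)/(X\times\mathbb P^{r-1})$. Its motive splits as the sum of the motives of the reduced symmetric powers. In other words,
\begin{equation}
\label{eq:dt}
\rM\big(K(X,r)\big)\cong\bigoplus_{i\geq1}M^{\mathrm c}\big(\Sym^i(X\times\Af^r)\big).
\end{equation}
For $X=\Spec k$ the summands are mixed Tate with coefficients in $\QQ$ and in each $\mathbb F_p$. For $k\subseteq\CC$ the Betti realization of $K(\Spec k,r)$ is the Eilenberg--MacLane space $K(\ZZ,2r)$.

\begin{lm}
\label{lm:em}
The $i$-th summand of~\eqref{eq:dt} lies in $\D_{r+i-1}$. In particular, $\rM(K(X,r))$ lies in $\D_r$ and is of finite type. If $X=\Spec k$, it is Tate-generated.
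\end{lm}
\begin{proof}
Taking barycentres in the first $r-1$ affine coordinates, we get $\Sym^i(X\times\Af^r)=\Af^{r-1}\times V$. Forgetting the last coordinate maps $V$ to a closed subvariety of $\Sym^i(X\times\Af^{r-1})$. Stratify the target by the multiplicities of points. Over each stratum the reduced preimage is a vector bundle of rank $i$, because $\Sym^m\Af^1=\Af^m$. The first two claims follow from localization and (W4).

Let $X=\Spec k$, and let $S$ be a summand. Both $S\otimes\QQ$ and $S\otimes\QQ/\ZZ$ lie in the localizing subcategory generated by the $\ZZ\{j\}$, hence so does $S$. As $\Hom(\ZZ\{j\},S[s])=0$ for $s>0$, the motive $S$ is built from cells $\ZZ\{j\}[s]$ with $s\geq0$. Therefore it is Tate-generated.
\end{proof}

\subsection{Finite quasi-smooth schemes}
For a scheme $Y$ let $\FQ^b_X(Y)$ be the space of finite quasi-smooth morphisms of derived schemes $Z\to Y$ of virtual dimension $-b$, together with a map $Z\to X$. The following is proven in~\cite[Section~3.4]{EHKSY}.

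\begin{tm}[Elmanto, Hoyois, Khan, Sosnilo, Yakerson]
\label{tm:ehksy}
For a smooth $X$ and $b\geq1$, the motivic localization of $\FQ^b_X$ is $\Oi(\MGL\wedge X_+\{b\})$.
\end{tm}

No group completion is needed here, since the space is connected.

\section{Argument with slice filtration}
\label{sec:slice}

\begin{lm}
\label{lm:fib}
Let $K\to Z\to Z'$ be a fibre sequence of connected sheaves of $\mathbb E_\infty$-groups.
\begin{enumerate}[\rm(i)]
\item If $K$ is $(e-1)$-connected, then the fibre of $M(Z)\to M(Z')$ is $e$-connective.
\item If $\rM(K)\in\D_e$ with $e\geq1$ and $M(Z')\in\D_0$, then $M(Z)\in\D_0$ and this fibre lies in $\D_e$.
\item If in {\rm(ii)} both $\rM(K)$ and $M(Z')$ are of finite type, or both are Tate-generated, then so is $M(Z)$.
\end{enumerate}
\end{lm}
\begin{proof}
Put $A=M(K)$, $I=\rM(K)$ and $N=M(Z)$. Then $A$ is an augmented commutative algebra with augmentation ideal $I$, and $N$ is an $A$-module. Since $Z'$ is connected, it is the quotient of $Z$ by $K$. Hence $M(Z')=\ZZ\otimes_AN$, and the fibre in question is $I\otimes_AN$.

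For any $A$-module $L$ the normalized bar construction gives an exhaustive increasing filtration on $I\otimes_AL$ with quotients
\begin{equation}
\label{eq:bar}
I^{\otimes(s+1)}\otimes L[s],\qquad s\geq0.
\end{equation}
This proves (i).

Assume that $I\in\D_e$. By~\eqref{eq:bar} with $L=\ZZ$, the motive $J=I\otimes_A\ZZ$ lies in $\D_e$. By Lemma~\ref{lm:closure} it inherits either property in (iii) from $I$.

Put $N_0=N$ and $N_{l+1}=I\otimes_AN_l$. Then $N_l$ is $l$-connective, and the cofibre of $N_{l+1}\to N_l$ is
$$
\ZZ\otimes_AN_l\cong J^{\otimes l}\otimes M(Z').
$$
So the cofibre of $N_l\to N$ lies in $\D_0$, and $N\in\D_0$ by Lemma~\ref{lm:approx}. Now~\eqref{eq:bar} shows that $N_l\in\D_{le}$. This gives (ii), and (iii) follows from Lemma~\ref{lm:closure}.
\end{proof}

\begin{prop}
\label{prop:lower}
Let $X$ be smooth projective and $r\geq1$. Let $E=E_r\leftarrow E_{r+1}\leftarrow\ldots$ be a tower of motivic spectra. Assume that $E_j$ is $j$-connective and that $E_j/E_{j+1}$ is a finite sum of copies of $\HZ\wedge X_+\{j\}$.

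Then $\rM(\Oi E)$ lies in $\D_r$ and is of finite type. If $X=\Spec k$, it is Tate-generated.
\end{prop}
\begin{proof}
The claims hold for each $E/E_j$ by induction, using Lemmas~\ref{lm:em} and~\ref{lm:fib}. Consider the fibre sequences
$$
\Oi E_j\to\Oi E\to\Oi(E/E_j).
$$
By Lemma~\ref{lm:fib}\,(i) and Lemma~\ref{lm:approx} we get $\rM(\Oi E)\in\D_r$. The same reasoning gives $\rM(\Oi E_j)\in\D_j$. By Lemma~\ref{lm:fib}\,(ii), the fibre of $\rM(\Oi E)\to\rM(\Oi(E/E_j))$ lies in $\D_j$. It remains to apply Lemma~\ref{lm:closure}.
\end{proof}

The statements about membership in $\D_r$ and $\D_j$ do not use finiteness. They remain valid if the quotients are $p$-localized, since $\D_j$ is closed under filtered colimits.

\section{Argument with smooth models}
\label{sec:smooth}

\subsection{General result}
Let $F$ be a presheaf of spaces on affine $k$-schemes of finite type, possibly singular. Consider two conditions.
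\begin{enumerate}
\item[(G)] The space $F(\varnothing)$ is contractible, and for closed immersions $Y_0\to Y_1$ and $Y_0\to Y_2$ one has
$$
F(Y_1\sqcup_{Y_0}Y_2)\simeq F(Y_1)\times_{F(Y_0)}F(Y_2).
$$
\item[(S)] Every point of $F(Y)$ is a pullback along a morphism from $Y$ to a smooth affine variety.
\end{enumerate}

\begin{tm}
\label{tm:smooth}
Assume that $k$ and the homotopy groups and sets of all $F(Y)$ are countable, and that $F$ satisfies {\rm(G)} and {\rm(S)}. Then there is a sequence of smooth affine varieties $U_1\to U_2\to\ldots$ over $F$ such that
\begin{equation}
\label{eq:sing}
\colim_i\,\big|U_i(V\times\Delta^\bullet)\big|\longrightarrow\big|F(V\times\Delta^\bullet)\big|
\end{equation}
is an equivalence for every smooth affine $V$. In particular, $\colim U_i\to F$ is a motivic equivalence.
\end{tm}
\begin{proof}
For a finite ordered simplicial complex $K$ let $\langle K\rangle$ be the corresponding union of faces of an algebraic simplex. Induction on the number of faces and (G) show that $F(V\times\langle K\rangle)$ is the space of maps of simplicial spaces from $K$ to $F(V\times\Delta^\bullet)$. The same is true for representable presheaves.

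By a \emph{lifting problem} for $U_i\to F$ we mean a smooth affine $V$, a pair $L\subseteq K$ of such complexes, and a homotopy commutative square
$$
\begin{array}{ccc}
V\times\langle L\rangle&\xrightarrow{\ f\ }&U_i\\
\downarrow&&\downarrow\\
V\times\langle K\rangle&\longrightarrow&F.
\end{array}
$$
Given one, choose a closed immersion $g\colon V\times\langle L\rangle\to\Af^N$. Then $(f,g)$ is also a closed immersion, and we can form the affine scheme of finite type
$$
Y=(U_i\times\Af^N)\sqcup_{V\times\langle L\rangle}(V\times\langle K\rangle).
$$
Map $U_i\times\Af^N$ to $F$ through $U_i$. By (G) we obtain a point of $F(Y)$, and by (S) a factorization $Y\to U_{i+1}\to F$ with $U_{i+1}$ smooth and affine. Define $U_i\to U_{i+1}$ using the zero section of $U_i\times\Af^N$.

The map $(f,g)$ extends to a map $V\times\langle K\rangle\to U_{i+1}$ over $F$. It is connected with $(f,0)$ by the $\Af^1$-homotopy $(f,tg)$, whose projection to $F$ is constant. So the image of our square in $U_{i+1}$ is homotopic to a square with a lift.

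Up to equivalence there are only countably many lifting problems for each $U_i$. Starting from $U_1=\varnothing$, we may therefore arrange that each of them is solved in this sense at some later stage.

Fix $V$, and put $S=\colim U_i(V\times\Delta^\bullet)$. By attaching simplices, factor $S\to F(V\times\Delta^\bullet)$ as an inclusion of simplicial sets $S\subseteq S'$ followed by a hypercover. A hypercover induces an equivalence on realizations. By simplicial approximation, any relative homotopy class of the pair $(|S'|,|S|)$ is represented by a simplicial map from a subdivision of $(\Delta^m,\partial\Delta^m)$. Such a map defines a lifting problem for some $U_i$, so the class is trivial. Hence~\eqref{eq:sing} is an equivalence. The last claim follows, as affine schemes form a basis of the topology.
\end{proof}

\subsection{The case of cobordism}

\begin{prop}
\label{prop:upper}
For a smooth projective $X$ the presheaf $\FQ^b_X$ satisfies {\rm(G)} and {\rm(S)}. If $k$ is countable, then so are the homotopy groups and sets of its values.
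\end{prop}
\begin{proof}
By Lurie's patching theorem~\cite[Sections~16.2 and~16.3]{Lu}, an affine derived scheme over $Y_1\sqcup_{Y_0}Y_2$ is the same as a compatible pair of affine derived schemes over $Y_1$ and $Y_2$. It is the pushout of these two, so maps to $X$ glue. Finiteness, quasi-smoothness and the virtual dimension can be checked over $Y_1$ and $Y_2$. This gives (G). Countability holds because the derived algebras in question are finitely presented over a countable ring.

To prove (S), take a point $(Z\to Y,\ Z\to X)$ with $Y$ affine, and let $Z_0$ be the classical scheme underlying $Z$. Choose closed immersions $Y\subseteq Y'=\Af^s$ and $Z\to\Af^N_Y$. The second is quasi-smooth, and its conormal sheaf $\mathcal N$ is a vector bundle of rank $N+b$.

Let $W$ be the henselization of $\Af^N_{Y'}$ along $Z_0$, and put $W_Y=W\times_{Y'}Y$. The bundle $\mathcal N$ extends to a bundle $\mathcal N'$ on $W$. By projectivity, the identity of $\mathcal N$ lifts to a map from $\mathcal N'|_{W_Y}$ to the fibre of $\mathcal O_{W_Y}\to\mathcal O_Z$. We get a cosection of $\mathcal N'|_{W_Y}$. By Nakayama's lemma and the comparison of cotangent complexes, its derived zero locus is $Z$. Extend the cosection to $W$, and let $Z'$ be the derived zero locus of the extension.

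Lift $Z\to X$ to an affine Jouanolou torsor $\widetilde X$ over $X$. As $\widetilde X$ is smooth and $(W,Z_0)$ is a henselian pair, $Z_0\to\widetilde X$ extends to $W$. The restriction of this extension to $Z$ is homotopic to the given map, again by smoothness.

All these data descend to an affine \'etale neighbourhood of $Z_0$ in $\Af^N_{Y'}$. After shrinking it we have a quasi-smooth, quasi-finite, affine $Z'\to Y'$ of virtual dimension $-b$, with a map to $X$, such that $Z'\times_{Y'}Y=Z$.

Now apply Zariski's main theorem and lift idempotents. Over the henselization of $Y'$ along $Y$, the scheme $Z'$ has an open and closed part which is finite and restricts to $Z$. This part is defined over an affine \'etale neighbourhood $U$ of $Y$ in $Y'$. It is the required point of $\FQ^b_X(U)$.
\end{proof}

\subsection{The case of cohomological invariants}
The next result is not needed for the main theorems. It refines the splitting families of Demarche--Florence~\cite{DF} by determining the motivic homotopy type of the family.

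\begin{tm}
\label{tm:sb}
Let $\alpha\in\HH^{n+1}(k,\mu_m^{\otimes n})$. There is a sequence of smooth affine varieties $U_i$ such that for every field extension $L/k$ one has $\alpha_L=0$ if and only if some $U_i$ has an $L$-point. In this case $\colim(U_i)_L$ is motivically equivalent to the Eilenberg--MacLane space $K(\ZZ/m(n),n)$.
\end{tm}
\begin{proof}
We may assume that $k$ is countable. Let $F(Y)$ be the space of null-homotopies of $\alpha_Y$ in the complex $R\Gamma_{\text{\'et}}(Y,\mu_m^{\otimes n})[n+1]$. Condition (G) is the Mayer--Vietoris property for closed covers. By Gabber's theorem~\cite{Ga}, this complex does not change when $Y$ is replaced by the henselization of an affine space along $Y$. This gives (S). Apply Theorem~\ref{tm:smooth}.

The field $L$ is a filtered colimit of smooth $k$-algebras, so~\eqref{eq:sing} passes to $L$. This proves the first claim. If $\alpha_L=0$, then $F_L$ is the space associated with $R\Gamma_{\text{\'et}}(-,\mu_m^{\otimes n})[n]$. By the norm residue theorem~\cite{Vo2} it is $K(\ZZ/m(n),n)$.
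\end{proof}

\section{Motives of Wilson spaces}
\label{sec:res}

\subsection{Twisted spaces}

\begin{tm}
\label{tm:twisted}
Let $X$ be a smooth projective variety over $k$, and $b\geq1$. Then the motive of $\Oi(\MGL\wedge X_+\{b\})$ is pure. If $X=\Spec k$, it is a direct sum of motives $\ZZ\{i\}$.
\end{tm}
\begin{proof}
Extension of scalars commutes with $\Oi$ and with $M$, and it preserves both conclusions. So we may assume that $k$ is countable. Denote the motive by $N$.

Apply Proposition~\ref{prop:lower} to the tower $E_j=f_{j-b}\MGL\wedge X_+\{b\}$. We see that $N\in\D_0$ is of finite type, and is Tate-generated if $X=\Spec k$. By Theorem~\ref{tm:ehksy}, Proposition~\ref{prop:upper} and Theorem~\ref{tm:smooth}, $N$ is the colimit of a sequence of motives of smooth varieties. The claim follows from Proposition~\ref{prop:pure}.
\end{proof}

Every Chow projector lifts to a cobordism projector~\cite{VY}, and a summand of a spectrum gives a retract of its infinite loop space. Hence purity holds with any effective Chow motive in place of $X$.

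\subsection{Even modules}
In this subsection $k=\QQ$, and $\Lambda$ is $\ZZ$ or $\ZZ_{(p)}$. We write $(-)(\CC)$ for Betti realization. We call a motivic space \emph{Tate} if its motive with $\Lambda$-coefficients is a direct sum of motives $\Lambda\{i\}$.

\begin{df}
An effective $\MGL\otimes\Lambda$-module $E$ is \emph{even} if for each $j\geq0$ the spectrum $f_jE$ is $j$-connective and $f_jE/f_{j+1}E\cong\HZ\{j\}\otimes A_j$ for a free $\Lambda$-module $A_j$ of finite rank.
\end{df}

The modules $f_0(\MGL\{b\})$ and $f_0(\BP n\{w\})$ are even. They have the same infinite loop spaces as $\MGL\{b\}$ and $\BP n\{w\}$.

Let $E$ be even. The slice spectral sequence gives $\pi_{2j,j}E=A_j=\pi_{2j}E(\CC)$, and the odd homotopy groups of $E(\CC)$ vanish. One also has $\Oi E\simeq A_0\times\Oi f_1E$.

Realization preserves products, colimits and connectivity of spaces. So it preserves the principal fibrations of the slice tower, and the case of Eilenberg--MacLane spaces implies that $(\Oi E)(\CC)\simeq\Oi(E(\CC))$.

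\begin{lm}
\label{lm:compare}
If $Z$ is a pointed Tate space and $E$ is even, then realization gives a bijection $[Z,\Oi E]\to[Z(\CC),\Oi E(\CC)]$.
\end{lm}
\begin{proof}
We use reduced cohomology. Since $Z$ is Tate, $\HH^{2j,j}(Z,A_j)=\HH^{2j}(Z(\CC),A_j)$. Moreover, $\HH^{2j+1,j}(Z,A_j)$ and the odd cohomology of $Z(\CC)$ vanish. Put $E^j=E/f_jE$. The exact sequence
$$
\HH^{2j,j}(Z,A_j)\to(E^{j+1})^{0,0}(Z)\to(E^j)^{0,0}(Z)\to0
$$
maps to its topological analogue, which is short exact. Hence its first arrow is injective, and the claim for $E^j$ follows by induction.

This injectivity also shows that the tower $(E^j)^{-1,0}(Z)$ has surjective transition maps. The corresponding topological groups vanish. As $E=\lim E^j$, we can pass to the limit.
\end{proof}

\begin{lm}
\label{lm:lowest}
Let $E$ be even, $j\geq1$, and let $A$ be an abelian group. Then $\widetilde\HH^{2a,a}(\Oi f_jE,A)$ vanishes for $a<j$. For $a=j$ the action on $\pi_{2j,j}$ identifies it with $\Hom(A_j,A)$.
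\end{lm}
\begin{proof}
Consider the maps
$$
\rM(\Oi f_jE)\to\rM\big(\Oi(\HZ\{j\}\otimes A_j)\big)\to A_j\{j\}.
$$
Both have fibres in $\D_{j+1}$, by Lemma~\ref{lm:em}, Lemma~\ref{lm:fib}\,(ii) and Proposition~\ref{prop:lower}. A $(j+1)$-effective motive has no cohomology in weights $\leq j$.
\end{proof}

\begin{prop}
\label{prop:even}
Let $E$ be even. Assume that $\HH_*(\Oi E(\CC),\Lambda)$ is free and concentrated in even degrees. Then $\Oi E$ is Tate.
\end{prop}
\begin{proof}
We may assume that $A_0=0$. A choice of bases of all $A_j$ defines a map
$$
\pi\colon P=\bigoplus_{j\geq1}\MGL\{j\}\otimes A_j\longrightarrow E
$$
which is surjective on $\pi_{2*,*}$. Both $P$ and the fibre $R$ of $\pi$ are even. Indeed, the slices of $R$ are given by the kernels of $\pi_{2j,j}(\pi)$. Connectivity of $f_jR$ follows from connectivity of its slices and of $f_aR$ for $a>j$.

The space $Z=\Oi P$ is Tate. For $\Lambda=\ZZ$ this follows from Theorem~\ref{tm:twisted}, since $Z$ is a filtered union of finite products of spaces $\Oi\MGL\{j\}$ with $j\geq1$. For $\Lambda=\ZZ_{(p)}$ it is the telescope of the integral space under multiplications by integers prime to $p$. These are isomorphisms on the $p$-local Tate motive, because they are so on its Betti realization.

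By our assumption, the Atiyah--Hirzebruch spectral sequences of $\Oi E(\CC)$ with coefficients in $P(\CC)$ and $E(\CC)$ degenerate. So the map $Z(\CC)\to\Oi E(\CC)$ has a pointed section $s$. By Lemma~\ref{lm:compare} there is a map $\varepsilon\colon Z\to Z$ realizing $s\pi$, and it satisfies
$$
\varepsilon^2\simeq\varepsilon,\qquad\pi\varepsilon\simeq\pi.
$$
The second homotopy defines an endomorphism $\varphi$ of the fibre $\Oi R$. The group $\pi_{2j,j}R$ is the kernel of $\pi$ on $\pi_{2j,j}P$, so $\varphi$ acts on it by zero.

Let $\iota_j\colon\Oi f_jR\to\Oi R$ be the natural map. We claim that $\varphi\iota_j$ factors through $\iota_{j+1}$. The obstruction to lifting it from $\Oi f_aR$ to $\Oi f_{a+1}R$ lies in $\widetilde\HH^{2a,a}(\Oi f_jR,\pi_{2a,a}R)$. By Lemma~\ref{lm:lowest} this group is zero for $a<j$. For $a=j$ the obstruction is the action of $\varphi$ on $\pi_{2j,j}R$, which is zero. This proves the claim.

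Therefore $\varphi^j$ factors through the $j$-connected sheaf $\Oi f_{j+1}R$, and the telescope of $\varphi$ is contractible. So the map from the telescope of $\varepsilon$ to the connected sheaf $\Oi E$ has contractible fibre, and is an equivalence. The motive of this telescope is the image of the idempotent $M(\varepsilon)$ on $M(Z)$. With $\Lambda$-coefficients it is a direct sum of motives $\Lambda\{i\}$.
\end{proof}

Now we can prove the Wilson space hypothesis.

\begin{tm}
\label{tm:wilson}
Let $k$ be a field of characteristic $0$. For every integer $b$ one has
$$
M\big(\Oi\MGL\{b\}\big)\cong\bigoplus_{i\geq0}\HH_{2i}\big(\underline{\MU}_{2b},\,\ZZ\big)\otimes\ZZ\{i\}.
$$
For every prime $p$, every $n\geq0$ and every $w\leq1+p+\ldots+p^n$ one has
$$
M\big(\Oi\BP n\{w\}\big)\otimes\ZZ_{(p)}\cong\bigoplus_{i\geq0}\HH_{2i}\big(\underline{\BP n}_{2w},\,\ZZ_{(p)}\big)\otimes\ZZ\{i\}.
$$
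\end{tm}
\begin{proof}
By extension of scalars we may assume that $k=\QQ$. By Wilson's theorems~\cite{Wi1,Wi2}, the homology groups on the right are free and the odd ones vanish. So the spaces are Tate by Proposition~\ref{prop:even}. The multiplicities are read off from the Betti realization.
\end{proof}

\subsection{Operations and Morava K-theory}
Recall that $\Omega^b(W)=\MGL^{2b,b}(W)$ for smooth $W$, where $\Omega^*$ is the theory of Levine--Morel~\cite{LM}, see~\cite{Ho}. An operation is a natural transformation of presheaves of pointed sets on smooth varieties. It need not be additive.

\begin{cl}
\label{cl:op}
Every operation $\Omega^b\to\Omega^c$ is induced by a pointed map $\Oi\MGL\{b\}\to\Oi\MGL\{c\}$ defined over $\QQ$, which is unique up to homotopy. In particular, the operation extends to
$$
\widetilde{\MGL}{}^{2b-s,b}(\mathcal Y)\to\widetilde{\MGL}{}^{2c-s,c}(\mathcal Y)
$$
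for all pointed motivic spaces $\mathcal Y$ and all $s\geq0$.
\end{cl}
\begin{proof}
By Vishik's theorem~\cite{Vi}, operations correspond bijectively to compatible families of transformations on products of infinite projective spaces. By Kashiwabara's theorem~\cite{Ka}, such families correspond to homotopy classes of pointed maps $\underline{\MU}_{2b}\to\underline{\MU}_{2c}$. By Theorem~\ref{tm:wilson} and Lemma~\ref{lm:compare}, each such class is the realization of a unique motivic one. The motivic map induces the given operation on products of projective spaces, hence on all smooth varieties.
\end{proof}

\begin{cl}
\label{cl:split}
Let $n\geq1$.
\begin{enumerate}[\rm(i)]
\item For $u\leq1+p+\ldots+p^{n-1}$ the map $\Oi\BP n\{u\}\to\Oi\BP{n-1}\{u\}$ has a pointed section.
\item For every pointed motivic space $\mathcal Y$, multiplication by $v_n$ is injective on $\widetilde{\BP n}{}^{a,w}(\mathcal Y)$ if $w\leq p+\ldots+p^n$ and $a\leq2w+1$.
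\end{enumerate}
\end{cl}
\begin{proof}
(i) The target is Tate by Theorem~\ref{tm:wilson}. Its realization has free even homology, so a topological section exists. Apply Lemma~\ref{lm:compare}.

(ii) Put $u=w-(p^n-1)$ and $a'=a-2p^n+1$. Then $u$ is as in (i), and $a'\leq2u$. The kernel of $v_n$ is the cokernel of
$$
\widetilde{\BP n}{}^{a',u}(\mathcal Y)\to\widetilde{\BP{n-1}}{}^{a',u}(\mathcal Y).
$$
This map is obtained by applying $\pi_{2u-a'}\mathrm{Map}_*(\mathcal Y,-)$ to the map in (i). Hence it is surjective.
\end{proof}

\begin{xm}
Let $X$ be a smooth projective variety with non-zero class in the coefficient ring of the $n$-th Morava K-theory, for instance, a norm variety of a non-zero symbol of degree $n+1$. Let $\mathcal X$ be its \v Cech simplicial scheme, and $\widetilde{\mathcal X}$ the cofibre of $\mathcal X_+\to S^0$.

The image of $\Omega_*(X)_{(p)}$ in $\LL_{(p)}$ is a finitely generated invariant ideal, so by Landweber's classification it contains a power of $v_n$. Since $X_+\wedge\widetilde{\mathcal X}$ is contractible, this ideal acts by zero on $\MGL_{(p)}\wedge\widetilde{\mathcal X}$. Corollary~\ref{cl:split} now shows that for every smooth $W$ the pullback
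$$
\BP n^{a,w}(W)\to\BP n^{a,w}(W\times\mathcal X)
$$
is bijective for $w\leq p+\ldots+p^n$ and $a\leq2w$.
\end{xm}

\end{document}
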